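\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thma*}{Theorem A}
\newtheorem*{thmb*}{Theorem B}
\newtheorem*{thmc*}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{facts}[thm]{Facts}
\newtheorem*{hyp*}{Hypotheses}
\newtheorem*{war*}{Warning}

\newcommand{\sfT}{\mathsf{T}}
\newcommand{\sfP}{\mathsf{P}}
\newcommand{\sfD}{\mathsf{D}}
\newcommand{\mcB}{\mathcal{B}}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\mfa}{\mathfrak{a}}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\mfq}{\mathfrak{q}}
\newcommand{\mfr}{\mathfrak{r}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\unit}{\mathbf{1}}
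\newcommand{\kos}{/\!\!/}
\newcommand{\cotens}{\mathbin{\square}}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Modu}{\mathsf{Mod}}
\DeclareMathOperator{\modu}{\mathsf{mod}}
\DeclareMathOperator{\RHom}{\mathbf{R}Hom}

\title{Big primes, finite Steenrod modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
\noindent
We classify, for every prime $p$, the thick subcategories of the bounded derived category of finite modules over the mod $p$ Steenrod algebra. The Balmer spectrum is the space of invariant homogeneous primes in the cohomology of Palmieri's Hopf algebra $D$. This settles his thick subcategory conjecture, with one necessary adjustment. We also establish at odd primes the nilpotence theorem and the Quillen stratification which he proved at the prime $2$. The main ingredient is a detection theorem for arbitrary unipotent affine group schemes, one step of whose proof uses the big primes of Balchin and Stevenson. Two examples show the results at work.
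\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Two regions of tensor-triangular geometry have been charted especially well. For finite spectra, thick subcategories are governed by chromatic height \cite{DHS,HS}. For finite groups, and later for finite group schemes, they are governed by the cohomology ring \cite{Quillen,BCR,FP,BIKP}. The Steenrod algebra $A$ sits on the border between the two: it is a union of finite dimensional Hopf algebras, and its modules are our first approximation to spectra.

The border has proved harder to survey than either side of it. The ring $\Ext_A^{**}(\FF_p,\FF_p)$ is far from noetherian and there is no order on which to induct. The landmark results are due to Palmieri \cite{PalAnn,PalMem}, who singled out the quotient
\[
D=A_*/(\xi_1^{p},\xi_2^{p^2},\xi_3^{p^3},\ldots)
\]
of the dual Steenrod algebra. For $p=2$ he proved that restriction to $D$ detects nilpotence, and that it identifies the cohomology of $A$, up to $F$-isomorphism, with the invariants in the cohomology of $D$. He conjectured that the thick subcategories of finite objects are classified by the finitely generated invariant radical ideals in the cohomology of $D$, and he left the odd-primary theory as an open problem. Thick subcategory theorems for the finite sub-Hopf algebras at $p=2$ were given by Hovey and Palmieri \cite{HP}. As far as we know, the conjecture for $A$ itself has remained open at every prime, and the other two theorems at every odd prime.

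The aim of this paper is to settle all three questions. Let $\sfT(A_*)$ be Palmieri's stable category of comodules. Its compact objects, which we call \emph{finite}, form the bounded derived category of finite graded $A$-modules. Let $R$ be the part of $H^{**}(D)$ of even total degree (all of it if $p=2$). It has a coaction of $C=\FF_p[\xi_1^p,\xi_2^{p^2},\ldots]$, and we call an ideal \emph{invariant} if it is a subcomodule. For a finite object $X$, let $I(X)\subseteq R$ be the radical ideal of classes acting nilpotently on $X|_D$.

\begin{thma*}
Let $p$ be any prime and let $X$ and $Y$ be finite objects of $\sfT(A_*)$.
\begin{itemize}
\item[(1)] We have $X\in\thick(Y)$ if and only if $I(X)\supseteq I(Y)$.
\item[(2)] The ideals $I(X)$ are precisely the radicals of the finitely generated invariant homogeneous ideals of $R$.
\item[(3)] The assignment $\mfp\mapsto\{X\mid I(X)\nsubseteq\mfp\}$ is a homeomorphism from the space of invariant homogeneous primes of $R$, with the Zariski topology, to $\Spc(\sfT(A_*)^c)$. Thick subcategories of finite objects correspond bijectively to Thomason subsets of this space.
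\end{itemize}
\end{thma*}

Thus the ideals in Palmieri's conjecture, with finite generation understood up to radical, classify the thick subcategories having a single generator. All others are directed unions of these. We will see that such unions really occur, so this adjustment cannot be avoided.

Our second theorem is new for odd $p$.

\begin{thmb*}
Let $p$ be any prime.
\begin{itemize}
\item[(1)] A morphism of $\sfT(A_*)$ with finite source which vanishes on restriction to $D$ is $\otimes$-nilpotent.
\item[(2)] Restriction $\Ext_A^{**}(\FF_p,\FF_p)\to H^{**}(D)^C$ is an $F$-isomorphism: its kernel is nil, and every homogeneous invariant has a $p^j$-th power in the image.
\end{itemize}
\end{thmb*}

The argument at $p=2$ runs through graded quotients of $A_*$ and rests on a nilpotence theorem of Lin \cite{Lin}. At odd primes the relevant graded quotients are more complicated \cite{Wilkerson,NP}, and the analogue of Lin's theorem was itself missing. We go around this obstacle by forgetting the grading and searching, over all field extensions, for a minimal subgroup on which a given ring survives.

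Once this subgroup is found, we use the prime \emph{localizing} ideals, or big primes, of Balchin and Stevenson \cite{BS}; Balmer's homological primes \cite{BaNil,BaHom} supply enough of them. A big prime avoiding our ring selects a point of the cohomology of the minimal subgroup, at which we can run a version of Serre's argument on Bocksteins \cite{Serre}. Call a group scheme \emph{elementary} if its coordinate ring is generated by primitive elements.

\begin{thmc*}
Let $G$ be any unipotent affine group scheme over a field of characteristic $p$, and let $B$ be a non-zero weak ring in $\sfT(G)$. Then there are a field extension $L$ and an elementary closed subgroup $E\subseteq G_L$ such that $B_L|_E\neq0$.
\end{thmc*}

For finite group schemes, detection theorems of this kind are due to Suslin, Friedlander and Bendel \cite{SFB} and to Bendel \cite{Bendel}. The point of Theorem~C is that it has no finiteness hypothesis.

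The following diagram summarizes the spaces involved, where $\Spec^{\mathrm h}$ denotes the homogeneous spectrum and $\mfp^\circ$ is the largest invariant ideal contained in $\mfp$.
\[
\xymatrix@C=4em{
\Spc(\sfT(D)^c)\ar[r]^-{\cong}\ar@{->>}[d] & \Spec^{\mathrm h}(R)\ar@{->>}[d]^-{\mfp\mapsto\mfp^\circ}\\
\Spc(\sfT(A_*)^c)\ar[r]^-{\cong} & \{\text{invariant homogeneous primes}\}
}
\]
Theorem~C is proved in Section~\ref{sec:elem} and Theorem~B(1) in Section~\ref{sec:nil}. Section~\ref{sec:D} treats the top row of the diagram, and Section~\ref{sec:comp} completes the proofs of Theorems~A and~B. We do not attempt a presentation of $R$ at odd primes.

We finish with two examples. In Section~\ref{sec:bts} we deduce the odd-primary form of Lin's theorem; in particular $b_{1,1}$ is nilpotent at every odd prime. In Section~\ref{sec:nogen} we show that the spectrum has infinite Krull dimension and exhibit a thick subcategory with no single generator.

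\section{Preliminaries}

\begin{hyp*}
Throughout $k=\FF_p$ and all fields have characteristic $p$. Hopf algebras are commutative and conilpotent, and are of one of three kinds: \emph{plain}, \emph{super} ($\ZZ/2$-graded), or \emph{graded} (connected and $\ZZ$-graded). In the last two cases comodules are graded too and the Koszul sign rule applies. For $p=2$, super means plain. The plain Hopf algebras are the coordinate rings of unipotent affine group schemes, and in that case we use whichever language is more convenient.
\end{hyp*}

\begin{war*}
Thick subcategories are understood to be closed under internal shifts. Ideals and primes in cohomology rings are homogeneous for all gradings present.
\end{war*}

\subsection{Stable categories of comodules}

For a Hopf algebra $\Gamma$ over a field $K$, let $\sfT(\Gamma)$ be the ind-completion of the bounded derived category of finite dimensional left comodules. Equivalently, it is the homotopy category of complexes of injective comodules \cite{HPS,PalMem}. It is a rigidly-compactly generated tensor-triangulated category, generated by the internal shifts of $\unit$, so its thick subcategories of compact objects are ideals. A comodule is regarded as the colimit of its finite dimensional subcomodules. Maps of Hopf algebras, field extensions, and forgetting gradings induce coproduct preserving tensor functors.

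We write $H^{s,t}(\Gamma,X)$ for the maps out of the shifts of $\unit$, where $s$ is the cohomological and $t$ the internal degree ($t=0$ in the plain case). Let $R(\Gamma)\subseteq H^{**}(\Gamma,\unit)$ be the commutative subring where $s+t$ is even, or the whole ring if $p=2$. For a finite sequence $z$ of homogeneous elements of $R(\Gamma)$, let $X\kos z$ be the tensor product of $X$ with the cones of the $z_i$. If $\mfp$ is a finitely generated ideal, $X\kos\mfp$ refers to some choice of generators.

\begin{facts}\label{facts:basic}
Let $X\in\sfT(\Gamma)$.
\begin{itemize}
\item[(i)] We have $X=0$ if and only if $H^{**}(\Gamma,X)=0$.
\item[(ii)] Cohomology commutes with field extensions, filtered colimits of fields and Hopf algebras, forgetting gradings, and external tensor products.
\item[(iii)] Let $\Gamma\to\Gamma'$ be a surjection of Hopf algebras which is graded, or finite dimensional, or given by a normal subgroup. Then $\Gamma$ is an injective $\Gamma'$-comodule and
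\[
H^{**}(\Gamma',X)\cong H^{**}(\Gamma,X\otimes(\Gamma\cotens_{\Gamma'}K)).
\]
In particular $X|_{\Gamma'}=0$ if and only if $X\otimes(\Gamma\cotens_{\Gamma'}K)=0$.
\item[(iv)] Each $z_i^2$ acts as zero on $X\kos z$. If $X$ is compact and each $z_i$ acts nilpotently on it, then $X\in\thick(\unit\kos z)$.
\item[(v)] For compact $Y$, let $L_Y\unit$ be the ring obtained by finite localization away from $Y$. A compact $X$ lies in $\thick(Y)$ if and only if $X\otimes L_Y\unit=0$. Localizing away from the cones of a multiplicative set of homogeneous elements inverts those elements in cohomology; this defines $X_\mfp$.
\end{itemize}
\end{facts}

For compact $X$, statements (ii) and (iii) are classical facts about the cobar complex. They extend to all $X$ because both sides are homological and preserve coproducts. For (iv) and (v) see \cite{HPS,BaSSS}.

\subsection{Big primes}

Let $\sfT$ be rigidly-compactly generated. The restricted Yoneda functor $X\mapsto\hat X$ to $\Modu\sfT^c$ is monoidal and takes values in flat objects. A \emph{homological prime} is a maximal proper Serre $\otimes$-ideal $\mcB$ of $\modu\sfT^c$. It lies in a unique maximal localizing ideal $\mcB'$, and $\mcB'\cap\modu\sfT^c=\mcB$ \cite[Theorem 3.11]{BaHom}. The associated \emph{big prime} is
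\[
\sfP_\mcB=\{X\in\sfT\mid\hat X\in\mcB'\}.
\]

A \emph{weak ring} is an object $B$ with a map $\eta\colon\unit\to B$ such that $B\otimes\eta$ is a split monomorphism. It is zero exactly when $\eta=0$. Weak rings are preserved by tensor products and tensor functors.

\begin{facts}\label{facts:big}
Let $\mcB$ range over the homological primes.
\begin{itemize}
\item[(i)] $\sfP_\mcB$ is a proper localizing ideal. If $X\notin\sfP_\mcB$ and $M\otimes\hat X\in\mcB'$, then $M\in\mcB'$. In particular the complement of $\sfP_\mcB$ is closed under $\otimes$. See \cite[\S5.2]{BS}.
\item[(ii)] A non-zero weak ring lies outside some $\sfP_\mcB$. For each $\mcB$ there is a weak ring $E_\mcB$ which lies outside $\sfP_\mcB$ and inside all the others. See \cite[\S4]{BaHom}.
\item[(iii)] A map $f$ of compact objects with $\im\hat f\in\mcB$ for all $\mcB$ is $\otimes$-nilpotent. See \cite{BaNil}.
\end{itemize}
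\end{facts}

\subsection{Smith's functors}

Vanishing of an exterior power is not available as a test of dimension in characteristic $p$, because exterior powers are not summands of tensor powers. The substitute below is a variant of the idempotents of J.~Smith \cite[Appendix C]{Ravenel}; see \cite{KL} for their use in comparing dimensions.

For $d\geq1$ consider the partition $\mu=(d,d-1,\ldots,1)$ of $\nu=d(d+1)/2$, which is $p$-regular. Choose an idempotent $e\in k\Sigma_\nu$ defining the projective cover of the simple module $D^\mu$. In any of our categories, let $S_dX$ be the image of $e$ on $X^{\otimes\nu}$. This construction commutes with tensor functors.

\begin{lem}\label{lem:smith}
\leavevmode
\begin{itemize}
\item[(1)] If $U$ is a sum of $m$ even internal shifts of $\unit$ (any internal shifts if $p=2$), then $S_dU=0$ if and only if $m<d$.
\item[(2)] If $g\otimes Z$ is a split monomorphism, then so is $S_d(g)\otimes Z$.
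\end{itemize}
\end{lem}
\begin{proof}
The module $(k^m)^{\otimes\nu}$ is a sum of the permutation modules $M^\lambda$ for which $\lambda$ has at most $m$ parts, and all of these occur. By \cite[Theorem 12.1]{James}, $D^\mu$ is a composition factor of $M^\mu$, and it is one of $M^\lambda$ only if $\mu$ dominates $\lambda$. The latter forces $\lambda$ to have at least $d$ parts. This proves (1).

For (2), the map $g^{\otimes\nu}\otimes Z$ is a composite of split monomorphisms, and $S_d(g)\otimes Z$ is a retract of it.
\end{proof}

\subsection{A non-vanishing lemma}

The following will be used twice. It is in the spirit of the passage to closed points in \cite{BIKP}.

\begin{lem}\label{lem:generic}
Let $\Gamma$ be plain or super. Let $R_1,R_2$ be commutative noetherian non-negatively graded $K$-algebras with $R_1^0=K$ and $R_2^0$ a field, and let $R_1\otimes_KR_2\to R(\Gamma)$ be a map of graded rings. Let $\mfq$ be a prime of $R_1\otimes_KR_2$ with contractions $\mfp_1,\mfp_2$. Suppose that $Z\neq0$ and that $H^{**}(\Gamma,Z)$ is a direct sum of modules $M_1\otimes_KM_2$, with $M_i$ both $\mfp_i$-local and $\mfp_i$-power torsion. Then $Z\kos z\neq0$ for every finite sequence $z$ of homogeneous elements of $\mfq$.
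\end{lem}
\begin{proof}
Let $\kappa_i$ be the graded residue field at $\mfp_i$, and let $\Lambda\neq0$ be the homogeneous localization of $\kappa_1\otimes_K\kappa_2$ at $\mfq$. Filter each $M_i$ by the annihilators of the powers of $\mfp_i$. This gives $H^{**}(Z_\mfq)$ an exhaustive increasing filtration with quotients free over $\Lambda$, not all zero.

Each $\kappa_i$ is a field or a Laurent polynomial ring over one, and $\kappa_1$ is finitely generated as a graded field. So $\kappa_1\otimes_K\kappa_2$ is finite free over a localization of a polynomial ring over a field, and $\Lambda$ is noetherian and Cohen--Macaulay. Choose a maximal $\Lambda$-regular sequence $w$ of homogeneous elements of $\mfq$. As $\mfq$ is generated in positive degrees, homogeneous prime avoidance shows that it is associated to $\Lambda/(w)$. It is therefore minimal, and $\Lambda/(w)$ is $\mfq$-power torsion.

The sequence $w$ is regular on $H^{**}(Z_\mfq)$. So $H^{**}(Z_\mfq\kos w)=H^{**}(Z_\mfq)/(w)$ is non-zero and $\mfq$-power torsion. No element of $\mfq$ acts invertibly on such a module, so these two properties persist on taking cones of elements of $\mfq$. Hence $Z_\mfq\kos w\kos z\neq0$, and so $Z\kos z\neq0$.
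\end{proof}

\section{Elementary subgroups}\label{sec:elem}

In this section all Hopf algebras are plain and $H$ is a unipotent affine group scheme.

\subsection{Points and Bocksteins}

We begin by using a big prime to locate a point at which a given ring is supported.

\begin{lem}\label{lem:point}
Let $B\in\sfT(H)$ be a non-zero weak ring, with $H$ defined over $K$. There are an algebraically closed extension $L$ of $K$ and an $L$-algebra map $\lambda\colon R(H_L)\to L$ such that $B_L\kos z\neq0$ for every finite sequence $z$ of homogeneous elements of $\ker\lambda$.
\end{lem}
\begin{proof}
Choose a big prime $\sfP=\sfP_\mcB$ not containing $B$. The homogeneous $z\in R(H)$ with $\unit\kos z\notin\sfP$ are the homogeneous elements of a prime $\mfp$ \cite{BaSSS}. Let $L$ be an algebraic closure of the fraction field of $R(H)/\mfp$, and let $\lambda\colon R(H)\otimes_KL\to L$ be the evident map.

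Given $z$, choose a finitely generated graded subalgebra $R_1\subseteq R(H)$ such that $z$ lies in $R_1\otimes_KL$. Put $\mfp_1=\mfp\cap R_1$ and $B'=(B\kos\mfp_1)_{\mfp_1}$. We have $B\kos\mfp_1\notin\sfP$ by primeness. The fibre of $B\kos\mfp_1\to B'$ lies in the localizing ideal generated by the cones of elements outside $\mfp_1$, and so lies in $\sfP$. Hence $B'\notin\sfP$, and in particular $B'\neq0$.

Its cohomology is $\mfp_1$-local and $\mfp_1$-power torsion. Apply Lemma~\ref{lem:generic} to $Z=B'_L$, with $R_2=M_2=L$ and with $\mfq$ generated by the homogeneous elements of $R_1\otimes_KL$ killed by $\lambda$. We get $B'_L\kos z\neq0$, and so $B_L\kos z\neq0$.
\end{proof}

We next recall the Steenrod operations on the cohomology of $H$ over a field $L$; see \cite{May} and \cite[\S1]{SFB}. They are additive and natural, and satisfy instability and the Cartan formulas. The operation $P^0$ (or $Sq^0$) is induced by the $p$-th power map of $L[H]$. The group $H^1$ consists of the classes $[x]$ of primitive elements $x\in L[H]$. Put $b(x)=\beta P^0[x]$ if $p$ is odd, and $b(x)=[x]^2$ if $p=2$. Up to a unit of $k$ this is the cobar class of $\sum_{0<i<p}\frac1p\binom pi\,x^i\otimes x^{p-i}$. It is additive in $x$ and $b(ax)=a^pb(x)$ for $a\in L$. For odd $p$ we have
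\[
P^0[x]=[x^p],\quad P^0b(x)=b(x^p),\quad P^1b(x)=b(x)^p,\quad \beta P^ib(x)=0\text{ for all }i.
\]

We also recall that the monomials with exponents less than $p$ in a basis of the primitives are linearly independent \cite[\S6]{MM}. The subalgebra generated by the primitives is therefore, as a coalgebra, a tensor product of the coalgebras $W(x)=\langle1,x,\ldots,x^{p-1}\rangle$.

\begin{lem}\label{lem:kernel}
Let $x\in L[H]$ be a non-zero primitive, viewed as a map $H\to\mathbb G_a$. If a weak ring $B\in\sfT(H)$ vanishes on $\ker x$, then for some $r$
\[
B\kos\bigl(b(x),b(x^p),\ldots,b(x^{p^{r-1}})\bigr)=0.
\]
\end{lem}
\begin{proof}
The coordinate ring of $H/\ker x$ is the subalgebra $L[x]$, so $B\otimes L[x]=0$. By compactness of $\unit$ there is a finite dimensional subcomodule $U\subseteq L[x]$, with unit map $u\colon\unit\to U$, such that $\eta\otimes u=0$. As $B$ is a weak ring, $B\otimes u=0$. Hence $U\to U/\unit$ becomes a split monomorphism on tensoring with $B$.

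Let $d=\dim U$. By Lemma~\ref{lem:smith} the comodule $M=S_dU$ is non-zero, while $B\otimes M$ is a summand of $B\otimes S_d(U/\unit)=0$.

For some $r$, the span $U_r$ of the $x^i$ with $i<p^r$ has dimension $p^r$ and $M$ is a comodule over it. As a coalgebra $U_r$ is the coordinate ring of the Frobenius kernel $\mathbb G_{a(r)}$. Form the tensor product of $M$ and $U_r$ as representations of $\mathbb G_{a(r)}$. The result is a sum of copies of $U_r$ and has a finite filtration by copies of $M$. These statements concern only the comodule structure, so $U_r\in\thick(M)$ in $\sfT(H)$. Thus $B\otimes U_r=0$.

Finally, multiplication gives $\bigotimes_{s<r}W(x^{p^s})\cong U_r$ as $H$-representations. For a primitive $y\neq0$, the exact sequence
\[
0\to L\to W(y)\xrightarrow{d/dy}W(y)\to L\to0
\]
generates the one dimensional group $H^2(W(y))$, and so represents a non-zero multiple of $b(y)$. Hence the cone of $b(y)$ lies in $\thick(W(y))$. The Koszul object in the statement is therefore in $\thick(U_r)$ and is killed by $B$.
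\end{proof}

The next lemma is a pointwise version of Serre's theorem \cite{Serre}. The sequence of operations is modelled on his, as adapted in \cite{Wilkerson,SFB}.

\begin{lem}\label{lem:serre}
Let $L$ be perfect and let $\lambda\colon R(H)\to L$ be an $L$-algebra map. Suppose that for every non-zero primitive $x$ there is an $s\geq 0$ with $\lambda(b(x^{p^s}))\neq0$. Then $H$ is elementary.
\end{lem}
\begin{proof}
Let $O\subseteq L[H]$ be the subalgebra generated by the primitives, and suppose that it is proper. Choose $z\notin O$ in the augmentation ideal, of least coradical filtration. Its reduced coproduct lies in $O\otimes O$ and defines a class $c\in H^2(O)$ which dies in the cohomology of $H$. This class is non-zero, since otherwise $z$ would differ from an element of $O$ by a primitive.

By the coalgebra decomposition of $O$ we can write
\[
c=\sum_{1\leq i<j\leq n}c_{ij}[x_i][x_j]+b(x_0),
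\]
where $x_1,\ldots,x_n$ are linearly independent primitives and $x_0$ is primitive. Extend $(c_{ij})$ to an alternating matrix. For odd $p$ we have $\beta P^0c=\sum_{i,j}c_{ij}^p\,b(x_i)[x_j^p]$. For $d\geq1$, the Cartan formulas then give
\[
P^{p^{d-2}}\cdots P^pP^1\beta P^0c=\sum_{i,j}c_{ij}^{p^d}\,b(x_i)^{p^{d-1}}[x_j^{p^d}].
\]
Applying $\beta P^{p^{d-1}}$ and then $(P^0)^s$, we find that in $R(H)$
\begin{equation}\label{eq:serre}
\sum_{i,j}c_{ij}^{p^{s+d+1}}\,b(x_i^{p^s})^{p^d}\,b(x_j^{p^{s+d}})=0\qquad(s\geq0,\ d\geq1).
\end{equation}
For $p=2$ we have $Sq^{2^{d-1}}\cdots Sq^2Sq^1c=\sum_{i,j}c_{ij}^{2^d}[x_i]^{2^d}[x_j^{2^d}]$. Squaring and applying $(Sq^0)^s$ again gives \eqref{eq:serre}.

Define $L$-linear forms on the primitives by $\ell_s(x)=\lambda(b(x^{p^s}))^{1/p^{s+1}}$. Applying $\lambda$ to \eqref{eq:serre} and taking $p^{s+d+1}$-th roots gives
\[
\sum_{i,j}c_{ij}\,\ell_s(x_i)\,\ell_{s+d}(x_j)=0.
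\]
So the alternating form $(c_{ij})$ vanishes on the span of the $\ell_s$. By hypothesis the $\ell_s$ have no common kernel, so they span the dual of $\langle x_1,\ldots,x_n\rangle$. Hence all $c_{ij}$ vanish.

Then $b(x_0)$ is zero in $R(H)$, and so are all the $b(x_0^{p^s})=(P^0)^sb(x_0)$. The hypothesis forces $x_0=0$. Thus $c=0$, a contradiction.
\end{proof}

\subsection{The detection theorem}

It remains to find a subgroup to which the three lemmas apply.

\begin{proof}[Proof of Theorem C]
Call a pair $(K,H)$ \emph{good} if $K$ is an extension of the ground field, $H\subseteq G_K$ is a closed subgroup, and $B_K|_H\neq0$. Start with $G$ itself. For as long as possible, replace a good pair $(K,H)$ by a good pair $(K',H')$ with $K\subseteq K'$ and $H'\subsetneq H_{K'}$. At limit ordinals take the union of the fields and the intersection of the subgroups. This pair is good because, by Facts~\ref{facts:basic}(ii), the unit of $B$ remains non-zero.

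The process stops. To see this, well-order a basis of the coordinate ring of $G$, and consider the basis vectors which occur as leading terms of elements of the ideal of $H$. This set is unchanged by field extension and grows strictly when the ideal does.

Let $(K,H)$ be the final pair, and apply Lemma~\ref{lem:point} to $B_K|_H$ to obtain $L$ and $\lambda$. If $x\in L[H]$ is a non-zero primitive then $\ker x$ is a proper subgroup of $H_L$, so $B_L$ vanishes on it. By Lemma~\ref{lem:kernel}, some $b(x^{p^s})$ lies outside $\ker\lambda$. By Lemma~\ref{lem:serre} the group $E=H_L$ is elementary.
\end{proof}

\section{The nilpotence theorem}\label{sec:nil}

Recall Milnor's description of $A_*$. Let $P_*=k[\xi_1,\xi_2,\ldots]$. Then $A_*=P_*$ if $p=2$, and $A_*=P_*\otimes\Lambda[\tau_0,\tau_1,\ldots]$ with $P_*$ in even degrees if $p$ is odd. With $\xi_0=1$,
\[
\Delta\xi_n=\sum_{i=0}^n\xi_{n-i}^{p^i}\otimes\xi_i,\qquad
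\Delta\tau_n=\tau_n\otimes1+\sum_{i=0}^n\xi_{n-i}^{p^i}\otimes\tau_i.
\]
For $p=2$, ignore all mention of the $\tau_n$. The algebra $C=k[\xi_1^p,\xi_2^{p^2},\ldots]$ is a sub-Hopf algebra, and $C=A_*\cotens_Dk$.

Let $G=\Spec P_*$, with the grading forgotten. Up to taking opposites, this is the group of additive power series $t+\sum\xi_it^{p^i}$ under composition. Let $G_D$ be the normal subgroup defined by the equations $\xi_j^{p^j}=0$, so that $k[G/G_D]=C$.

\subsection{Elementary subgroups of the Steenrod group}

We do not need to classify these, only to locate them.

\begin{lem}\label{lem:inD}
For any field $L$, every elementary subgroup $E\subseteq G_L$ is contained in $(G_D)_L$.
\end{lem}
\begin{proof}
The group $E$ is commutative and killed by $p$. Additive power series over a field form a domain of characteristic $p$, so $G$ has no field-valued points of order $p$. Hence every $\xi_i$ with $i\geq1$ is nilpotent in $O=L[E]$.

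For $a\geq0$, let $O_a=\{f\in O\mid f^{p^a}=0\}$. Let $\mu(a)$ be the least $i\geq1$ with $\xi_i\notin O_a$, or $\infty$ if there is none, and put $\mu(\infty)=\infty$. The function $\mu$ is non-decreasing.

Consider the reduced coproducts $\sum_{i+l=n}\xi_l^{p^i}\otimes\xi_i$, with $i,l\geq1$, in $O/O_a\otimes O/O_b$. A term is non-zero exactly when $\xi_i\notin O_b$ and $\xi_l\notin O_{a+i}$. So the least $n$ for which the sum is non-zero is $\mu(b)+\mu(a+\mu(b))$, and for this $n$ it has exactly one non-zero term. Commutativity of $E$ now gives
\begin{equation}\label{eq:mu}
\mu(b)+\mu(a+\mu(b))=\mu(a)+\mu(b+\mu(a))\qquad(a,b\geq0).
\end{equation}

We may assume that $m=\mu(0)$ is finite. Let $h\geq1$ be least with $\xi_m^{p^h}=0$. Then $\mu(a)=m$ for $a<h$, and $\mu(h)>m$. We use \eqref{eq:mu} three times.
\begin{itemize}
\item For $(a,b)=(h-1,h)$ the left side is at least $m+1+\mu(h+m)$ and the right side is $m+\mu(h+m)$. So $\mu(h+m)=\infty$.
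\item For $(a,b)=(0,h-1)$ we get $\mu(m)=\mu(h-1+m)\geq\mu(h)>m$. So $m\geq h$.
\item For $(a,b)=(0,m)$ the right side is $m+\mu(2m)=\infty$. So $\mu(\mu(m))=\infty$.
\end{itemize}
If $j<m$ then $\xi_j=0$. If $m\leq j<\mu(m)$ then $\xi_j^{p^m}=0$. If $j\geq\mu(m)$ then $\mu(j)=\infty$. In every case $\xi_j^{p^j}=0$.
\end{proof}

\subsection{Nilpotence}

Let $U$ be a finite dimensional graded $C$-comodule with a monomorphism $u\colon k\to U$ of degree zero. We write $\epsilon_U\colon\Sigma^{-1}(U/k)\to\unit$ for the fibre of $u$.

\begin{prop}\label{prop:eps}
The map $\epsilon_U$ is $\otimes$-nilpotent in $\sfT(A_*)$.
\end{prop}
\begin{proof}
First work in $\sfT(G)$, and let $\mcB$ be a homological prime. By Theorem~C and Lemma~\ref{lem:inD}, the weak ring $E_\mcB$ is non-zero on $G_D$. So $E_\mcB\otimes C$ is a non-zero weak ring. By Facts~\ref{facts:big}(ii) it lies outside some big prime, which can only be $\sfP_\mcB$. Thus $C\notin\sfP_\mcB$.

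The map $u\otimes C$ is a split monomorphism, since $C$ is an injective $C$-comodule. So $\epsilon_U\otimes C=0$, and by flatness $(\im\hat\epsilon_U)\otimes\hat C=0$. Facts~\ref{facts:big}(i) gives $\im\hat\epsilon_U\in\mcB$. As $\mcB$ was arbitrary, $\epsilon_U$ is $\otimes$-nilpotent in $\sfT(G)$ by Facts~\ref{facts:big}(iii).

Forgetting the grading is faithful on compact objects, so $\epsilon_U$ is $\otimes$-nilpotent over the graded Hopf algebra $P_*$. Now apply the tensor functor induced by $P_*\subseteq A_*$.
\end{proof}

\begin{proof}[Proof of Theorem B(1)]
By duality we may assume that the morphism is $f\colon\unit\to Y$. It vanishes on $D$, so the composite $\unit\to Y\to Y\otimes C$ is zero. By compactness the composite $\unit\to Y\to Y\otimes U$ is zero for some finite dimensional subcomodule $U\subseteq C$ containing $1$. Thus $f$ factors through $Y\otimes\epsilon_U$, and Proposition~\ref{prop:eps} applies.
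\end{proof}

\begin{cor}\label{cor:rings}
A weak ring in $\sfT(A_*)$ which vanishes on $D$ is zero.
\end{cor}
\begin{proof}
Its unit $\eta$ is $\otimes$-nilpotent, and every $B\otimes\eta^{\otimes n}$ is a split monomorphism.
\end{proof}

\section{The spectrum of $D$}\label{sec:D}

The Hopf algebra $D$ is the union of the finite dimensional sub-Hopf algebras $D_n$ generated by the $\xi_i$ and $\tau_i$ with $i\leq n$. At odd primes these are not ordinary group schemes, and so the known classification theorems do not apply as they stand. We extend them by a reduction to the diagonal.

\subsection{The diagonal}

We use two results about finite dimensional Hopf algebras.

\begin{facts}\label{facts:finite}
\leavevmode
\begin{itemize}
\item[(i)] If $\Gamma$ is graded and finite dimensional, then $R(\Gamma)$ is a finitely generated algebra and the cohomology of each compact object is a finitely generated module over it \cite{Wilkerson}.
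\item[(ii)] Let $N$ be a finite unipotent group scheme over a field, and let $X$ and $Y\neq0$ be compact in $\sfT(N)$. If the support of the $R(N)$-module $H^*(N,X)$ is contained in that of $H^*(N,Y)$, then $X\in\thick(Y)$.
\end{itemize}
\end{facts}

Statement (ii) is proved for the stable module category in \cite{FP} and \cite[\S10]{BIKP}. It lifts to the derived category because $\thick(Y)$ contains the tensor product of $Y$ with the regular representation, and hence all perfect complexes.

\begin{lem}\label{lem:diag}
Let $\Gamma=D_n$, regarded as a super Hopf algebra. There is a finite sequence $\zeta$ of homogeneous elements of $R(\Gamma)$ with the following property. If $Z\in\sfT(\Gamma\otimes\Gamma)$ vanishes on restriction along the multiplication $\Gamma\otimes\Gamma\to\Gamma$, then $Z\kos(\zeta\otimes1-1\otimes\zeta)=0$.
\end{lem}
\begin{proof}
Let $k[N]\subseteq\Gamma$ be the plain sub-Hopf algebra generated by the $\xi_i$. The multiplication factors through
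\[
\Gamma'=\Gamma\otimes_{k[N]}\Gamma=k[N]\otimes\Lambda[\tau_i',\tau_i''].
\]
Put $\theta_i=\tau_i'-\tau_i''$, so that $\Gamma'\cotens_\Gamma k=\Lambda[\theta_i]$. We treat the two steps in turn; for $p=2$ the first is vacuous.

Consider the Koszul complex $\Omega=\Lambda[\tau_i]\otimes k[a_i]$ with $d\tau_i=a_i$. The coaction $\tau_m\mapsto\Delta\tau_m$, $a_m\mapsto\sum\xi_{m-i}^{p^i}\otimes a_i$ makes it a differential graded $\Gamma$-comodule algebra resolving $k$. For $q=p^n$ the cycles $a_m^q$ are invariant, and so define classes $\alpha_m\in R(\Gamma)$.

Over $\Gamma'$, the subalgebra $\Omega_\theta=\Lambda[\theta_i]\otimes k[a_i'-a_i'']$ of $\Omega\otimes\Omega$ also resolves $k$. Multiplication by $(a_m'-a_m'')^q=(a_m')^q-(a_m'')^q$ on it represents $\alpha_m\otimes1-1\otimes\alpha_m$. These elements form a regular sequence. So the restriction of $\unit\kos(\alpha\otimes1-1\otimes\alpha)$ to $\Gamma'$ is, up to a shift, the quotient of $\Omega_\theta$ by them. This is a bounded complex whose terms are tensor products of $\Lambda[\theta_i]$ with finite dimensional comodules, so it lies in $\thick(\Lambda[\theta_i])$. By Facts~\ref{facts:basic}(iii) we conclude that
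\[
Z'=Z\kos(\alpha\otimes1-1\otimes\alpha)
\]
vanishes on $\Gamma'$.

It follows that $Z'\otimes M=0$, where $M=(\Gamma\otimes\Gamma)\cotens_{\Gamma'}k$ is the inflation of $k[N\times N]\cotens_{k[N]}k$. The cohomology of the latter over $N\times N$ is $H^*(N)$, whose support is the diagonal. Let $\gamma$ be a sequence of homogeneous generators of $R(N)$. By Facts~\ref{facts:finite}(ii), $\unit\kos(\gamma\otimes1-1\otimes\gamma)$ lies in $\thick(M)$, and so is killed by $Z'$. Take for $\zeta$ the sequence $\alpha$ followed by the inflation of $\gamma$.
\end{proof}

\subsection{Koszul objects suffice}

For compact $X\in\sfT(D)$, we again write $I(X)\subseteq R=R(D)$ for the radical ideal of classes acting nilpotently on $X$. Note that $X\in\thick(Y)$ implies $I(X)\supseteq I(Y)$.

\begin{prop}\label{prop:D}
For every compact $X\in\sfT(D)$ there is a finite sequence $z$ in $R$ such that $\thick(X)=\thick(\unit\kos z)$. Moreover $I(\unit\kos z)=\sqrt{(z)}$. Consequently $X\in\thick(Y)$ if and only if $I(X)\supseteq I(Y)$.
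\end{prop}
\begin{proof}
Every compact object is inflated from some $D_n$, so for the first statement we may work over $\Gamma=D_n$. Let $\mfa\subseteq R(\Gamma)$ be the annihilator of $H^{**}(\Gamma,X)$. As the shifts of $\unit$ generate the compact objects, the elements of $\mfa$ act nilpotently on $X$. So $X\in\thick(\unit\kos\mfa)$.

For the converse we must show that $W=(L_X\unit)\kos\mfa$ is zero. Suppose not, and remember only the parity of the internal grading. We have $W\otimes X=0$, and the cohomology of $W$ is $\mfa$-power torsion. Choose a minimal prime $\mfp$ in its support. Then $\mfp\supseteq\mfa$, and $W_\mfp$ has non-zero cohomology which is $\mfp$-local and $\mfp$-power torsion. The same holds for $X'=(X\kos\mfp)_\mfp$, by Facts~\ref{facts:finite}(i) and Nakayama's lemma.

The external product $Z=W_\mfp\boxtimes X'$ restricts along the multiplication to $W_\mfp\otimes X'=0$. So $Z\kos(\zeta\otimes1-1\otimes\zeta)=0$ by Lemma~\ref{lem:diag}.

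On the other hand, by the K\"unneth formula $Z$ satisfies the hypotheses of Lemma~\ref{lem:generic}, with $R_1=R_2=R(\Gamma)$ and with $\mfq$ the preimage of $\mfp$ under multiplication. (The Koszul signs only twist the action on some summands by $r\mapsto(-1)^{|r|}r$, which preserves $\mfp$.) The elements $\zeta_i\otimes1-1\otimes\zeta_i$ lie in $\mfq$, so we have a contradiction.

For the second statement, $\sqrt{(z)}\subseteq I(\unit\kos z)$ by Facts~\ref{facts:basic}(iv). A class acting nilpotently on $\unit\kos z$ does so over some $D_n$. There, by Nakayama's lemma, the cohomology of $\unit\kos z$ is supported at every prime containing $z$, so the class lies in $\sqrt{(z)}$.

The last statement follows from the first two and Facts~\ref{facts:basic}(iv).
\end{proof}

\section{Comparison maps}\label{sec:comp}

We now descend from $D$ to $A_*$, first for spectra and then for cohomology rings. For $X\in\sfT(A_*)$, the usual coaction of $C$ on $H^{**}(D,X)$ is, up to the antipode, the composite
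\begin{equation}\label{eq:coaction}
H^{**}(D,X)\cong H^{**}(A_*,X\otimes C)\longrightarrow H^{**}(D,X\otimes C)=H^{**}(D,X)\otimes C.
\end{equation}

\subsection{Thick subcategories}

If $\mfp\subset R$ is prime, the largest invariant ideal inside it is $\mfp^\circ=\ker(R\to(R/\mfp)\otimes C)$. This is prime because $C$ is a polynomial ring. So the radical of an invariant ideal is an intersection of invariant primes, and in particular is invariant.

\begin{prop}\label{prop:realize}
If $\mfa$ is the radical of a finitely generated invariant ideal of $R$, then $\mfa=I(X)$ for some finite $X\in\sfT(A_*)$.
\end{prop}
\begin{proof}
We may assume that $\mfa$ is proper and is not the nilradical. After taking powers, $\mfa=\sqrt{(y_1,\ldots,y_r)}$, where the $y_i$ all have the same even cohomological degree $n$. For odd $p$ their internal degrees are then even.

Write the coaction on $y_i$ as $\sum_jz_{ij}\otimes c_{ij}$ with $z_{ij}\in\mfa$. The class $y_i^p\in H^{**}(A_*,C)$ comes from a class in $H^{**}(A_*,U_i)$, for some finite dimensional subcomodule $U_i\subseteq C$. By \eqref{eq:coaction} the restriction of this class to $D$ is $\sum_jz_{ij}^p\otimes c_{ij}^p$. Its coordinates in a homogeneous basis of $U_i$ are $k$-linear combinations of the $z_{ij}^p$. They are therefore $p$-th powers of elements of $\mfa$, and their span contains $y_i^p$.

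Let $U$ be the sum of suitable internal shifts of the $U_i$, and put $d=\dim U$. We have produced a triangle in $\sfT(A_*)$
\[
\Sigma^{-pn}\unit\xrightarrow{\;w\;}U\xrightarrow{\;g\;}Y.
\]
Over $D$, the object $U$ is a sum of $d$ internal shifts of $\unit$, even ones if $p$ is odd. The components of $w$ are $z_1^p,\ldots,z_d^p$, with $\sqrt{(z)}=\mfa$. We take $X=S_dY$, and compute in $\sfT(D)$.

After inverting $z_j$, the object $Y$ is a sum of $d-1$ of the summands of $U$. So $X$ becomes zero by Lemma~\ref{lem:smith}(1). Thus $z_j\in I(X)$ for each $j$, and $\mfa\subseteq I(X)$.

Conversely $w\otimes(\unit\kos z)=0$ by Facts~\ref{facts:basic}(iv), so $g\otimes(\unit\kos z)$ is a split monomorphism. By Lemma~\ref{lem:smith}, $(S_dU)\kos z$ is a summand of $X\kos z$, and $S_dU$ is a non-zero sum of shifts of $\unit$. Hence $\unit\kos z\in\thick(X|_D)$, and $I(X)\subseteq I(\unit\kos z)=\mfa$.
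\end{proof}

\begin{proof}[Proof of Theorem A]
(1) Only one direction needs proof. If $I(X)\supseteq I(Y)$, then $X|_D\in\thick(Y|_D)$ by Proposition~\ref{prop:D}. So the ring $X\otimes X^\vee\otimes L_Y\unit$ vanishes on $D$, and it is zero by Corollary~\ref{cor:rings}. As $X$ is a retract of $X\otimes X^\vee\otimes X$, we get $X\otimes L_Y\unit=0$. That is, $X\in\thick(Y)$.

(2) The ideal $I(X)$ is the radical of the kernel of the comodule map $R\to H^{**}(D,X\otimes X^\vee)$, so it is invariant. By Proposition~\ref{prop:D} it is the radical of a finitely generated ideal. The generators lie in a finite dimensional subcomodule of $I(X)$, so that ideal may be taken invariant. The converse is Proposition~\ref{prop:realize}.

(3) The invariant radical ideals form a coherent frame, whose finitely presented elements are the ideals in (2). Its meet-prime elements are the invariant primes. Indeed, let $\mfa$ be meet-prime and $xy\in\mfa$. The invariant radical ideals generated by $x$ and by $y$ have intersection inside every invariant prime containing $\mfa$, and so inside $\mfa$. Hence $x$ or $y$ lies in $\mfa$. By Stone duality the invariant primes form a spectral space, whose lattice of quasi-compact opens is the lattice of ideals in (2).

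By (1) and (2), this lattice is opposite to the lattice of subcategories $\thick(X)$. So is the lattice of quasi-compact opens of the Balmer spectrum \cite{BaSpec}. A spectral space is determined by its lattice of quasi-compact opens. We therefore get a homeomorphism matching $V(I(X))$ with the support of $X$, which is the stated map. The final assertion is Balmer's classification theorem \cite{BaSpec}.
\end{proof}

The same argument, with Proposition~\ref{prop:D} in place of (1) and (2), identifies $\Spc(\sfT(D)^c)$ with $\Spec^{\mathrm h}(R)$. As $I(X)\subseteq\mfp$ if and only if $I(X)\subseteq\mfp^\circ$, we obtain the diagram in the introduction.

\subsection{Quillen stratification}

To lift invariants we play two estimates against each other. The first says that $p$-th powers survive $p$ times as long in a spectral sequence. It is a form of Kudo's theorem (cf.\ \cite{Singer,Sawka}), and we include a proof of the version we need.

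\begin{lem}\label{lem:kudo}
Let $F_\bullet$ be an $E_\infty$-algebra in increasingly filtered complexes of graded $k$-vector spaces. Let $y\in H^{n,t}(F_v/F_{v-1})$, with $n+t$ even or $p=2$. If $y$ lifts to $F_v/F_{v-r}$, then $y^p$ lifts to $F_{pv}/F_{pv-pr}$.
\end{lem}
\begin{proof}
A lift is a filtered map $Z\to F$, where $Z$ has basis $a,b$ with $da=b$. Here $a$ has degree $(n,t)$ and filtration $v$, and $b$ has filtration $v-r$. This map induces $S=(Z^{\otimes p})_{h\Sigma_p}\to F$, carrying $a^p$ to $y^p$ on the associated graded. It suffices to lift $a^p$ to $S_{pv}/S_{pv-pr}$.

The filtration of $S$ jumps only at the indices $pv-ir$ with $0\leq i\leq p$. The quotient there is the homotopy orbits of $\Sigma_{p-i}\times\Sigma_i$ on the line spanned by $a^{p-i}b^i$. For $0<i<p$ this group has order prime to $p$. Since $a$ has even total degree and $b$ odd, the quotient vanishes for $1<i<p$ and is spanned by $a^{p-1}b$ for $i=1$. So the obstruction to lifting lies on this last line. Computing in $Z^{\otimes p}$, it is $p\,a^{p-1}b=0$.
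\end{proof}

The second estimate is a vanishing line of arbitrarily small slope. Finite comodules with such lines go back to Mitchell \cite{Mitchell}, and their interplay with nilpotence to \cite{HS,HPSm}.

\begin{lem}\label{lem:line}
For every $c>0$ there is a finite dimensional $C$-comodule $U$ in non-negative degrees, with a monomorphism $k\to U$ of degree zero, such that
\[
H^{s,t}(C,U\otimes M)=0\quad\text{for }t<cs
\]
whenever $M$ is a $C$-comodule in non-negative degrees.
\end{lem}
\begin{proof}
Let $C'$ be the image of $C$ in the finite dimensional Hopf algebra
\[
P_*/(\xi_1^{p^n},\xi_2^{p^{n-1}},\ldots,\xi_n^p,\xi_{n+1},\xi_{n+2},\ldots),
\]
with $n$ so large that $C\to C'$ is bijective in degrees below $c$. Choose a finite dimensional subcomodule $V\subseteq C$ mapping onto $C'$, and put $d=\dim V$.

The surjection $V\to C'$ splits over $C'$, since $C'$ is projective as well as injective. For degree reasons the splitting sends $1$ to $1$. Thus $k\to V$ is zero in the stable module category of $C'$, and $V\to V/k$ is a split monomorphism there. By Lemma~\ref{lem:smith} the comodule $S_dV$ is non-zero and is stably a summand of $S_d(V/k)=0$. So it is injective over $C'$. Let $U$ be its shift with bottom degree zero. Any non-zero element of that degree gives a monomorphism $k\to U$.

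Put $J=C\cotens_{C'}k$. As $C\cong J\otimes C'$ as graded vector spaces \cite{MM}, the quotient $J/k$ lives in degrees at least $c$. If a $C$-comodule $M'$ is injective over $C'$, then $H^{s,*}(C,J\otimes M')=0$ for $s>0$. So $H^{s,t}(C,M')$ is a quotient of $H^{s-1,t}(C,(J/k)\otimes M')$. The new coefficients are again injective over $C'$. Starting from $M'=U\otimes M$ and iterating $s$ times gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem B(2)]
The kernel is nil by part (1). Let $y\in H^{n,t}(D)$ be invariant. We may assume that $n>0$. We may also assume that $p=2$ or $n+t$ is even, since otherwise $y^2=0$.

Let $\sfD(C)$ be the derived $\infty$-category of graded $C$-comodules. Let $\mcM\in\sfD(C)$ be the image of $k$ under the right adjoint of inflation $\sfD(C)\to\sfD(A_*)$. It is an $E_\infty$-algebra with cohomology comodules $H^{v,*}(D)$. Its truncations $\mcM_v=\tau^{\leq v}\mcM$ form a filtered $E_\infty$-algebra, and so do the complexes $F_v=\RHom_C(k,\mcM_v)$. This is the Cartan--Eilenberg filtration. In particular $H^{v,*}(F_v)=H^{v,*}(A_*)$, the group $H^{v,*}(F_v/F_{v-1})$ consists of the invariants in $H^{v,*}(D)$, and the map between them is restriction.

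Choose $U$ as in Lemma~\ref{lem:line} with $c>2t$, and put $\bar U=U/k$. By Proposition~\ref{prop:eps} there is an $m\geq1$ such that $\epsilon_U^{\otimes m}$ inflates to zero. By adjunction the composite $\Sigma^{-m}\bar U^{\otimes m}\to k\to\mcM$ is zero. Its source is in cohomological degree $m$, so the corresponding map to $\mcM_m$ is zero too. Multiplying by $\mcM_v$, we see that for every $v$ the composite
\begin{equation}\label{eq:null}
\Sigma^{-m}\bar U^{\otimes m}\otimes\mcM_v\xrightarrow{\;\epsilon_U^{\otimes m}\otimes1\;}\mcM_v\longrightarrow\mcM_{v+m}
\end{equation}
is zero.

Now let $q=p^j\geq2m$ and $v=nq-q$. By $j$ applications of Lemma~\ref{lem:kudo}, the class $y^q$ lifts to $F_{nq}/F_v$. Let $o\in H^{nq+1,tq}(C,\mcM_v)$ be the boundary of such a lift. For $0\leq i<m$ the group
\[
H^{nq+1,tq}(C,\Sigma^{-i}\bar U^{\otimes i}\otimes U\otimes\mcM_v)
\]
is built from groups $H^{s,tq}(C,U\otimes M)$, with $M$ in non-negative degrees and $s\geq q+1-i>q/2$. These vanish by Lemma~\ref{lem:line}, since $cs>tq$. So $o$ lifts successively along $m$ copies of $\epsilon_U$.

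By \eqref{eq:null}, $o$ dies in $F_{v+m}$, and hence in $F_{nq-1}$ because $v+m\leq nq-1$. Its image there is the boundary of $y^q\in H^{nq}(F_{nq}/F_{nq-1})$. Therefore $y^q$ lifts to $H^{nq,tq}(F_{nq})=H^{nq,tq}(A_*)$.
\end{proof}

\section{An example: the classes $b_{t,s}$}\label{sec:bts}
\setcounter{subsection}{1}
\setcounter{thm}{0}

Let $\Gamma$ be a graded quotient Hopf algebra of $A_*$ in which $\xi_t^{p^s}$ is primitive, and write $b_{t,s}=b(\xi_t^{p^s})\in H^{2,*}(\Gamma)$. For $p=2$, Lin \cite{Lin} proved that this class is nilpotent when $s\geq t$. The odd-primary statement is the missing input identified in Palmieri's discussion \cite[\S5.4]{PalMem}. For us it is a consequence.

\begin{prop}
Let $p$ be any prime. If $s\geq t$, then $b_{t,s}$ is nilpotent in $H^{**}(\Gamma)$. In particular $b_{1,s}$ is nilpotent in $\Ext_A^{**}(\FF_p,\FF_p)$ for every $s\geq1$.
\end{prop}
\begin{proof}
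As $\xi_t^{p^s}\in C$, the class is inflated from the image $C'$ of $C$ in $\Gamma$. Since $C$ is an injective $C'$-comodule, the class dies in $H^{2,*}(\Gamma,C)$. It therefore dies in $H^{2,*}(\Gamma,U)$ for some finite dimensional subcomodule $U\subseteq C$ containing $1$. So it factors through the restriction of $\epsilon_U$, which is $\otimes$-nilpotent by Proposition~\ref{prop:eps}.
\end{proof}

\begin{rem}
The proof gives no bound on the order of nilpotence. It would be interesting to have one, even for $b_{1,1}$.
\end{rem}

\section{An example: no single generator}\label{sec:nogen}
\setcounter{subsection}{1}
\setcounter{thm}{0}

Fix $m\geq1$ and consider
\[
E=k[\xi_m,\xi_{m+1},\ldots]/(\xi_j^{p^m}\mid j\geq m).
\]
This is a quotient of $D$ in which every $\xi_j$ is primitive. It is also the coordinate ring of a normal subgroup of $G$, namely the intersection of the $m$-th Frobenius kernel with the group of series $t+\xi_mt^{p^m}+\cdots$.

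Modulo nilpotents, $R(E)$ is a polynomial ring $S$ on classes $y_{j,s}$ with $j\geq m$ and $0\leq s<m$. Here $y_{j,s}=b(\xi_j^{p^s})$ if $p$ is odd, and $y_{j,s}=[\xi_j^{2^s}]$ if $p=2$. Conjugation by $G$ fixes the leading coefficient $\xi_m$, so it fixes the subring
\[
S_0=k[y_{m,0},\ldots,y_{m,m-1}].
\]
Restriction $R\to S$ is $G$-equivariant. It is also integral, by Facts~\ref{facts:basic}(iii) and Facts~\ref{facts:finite}(i) applied to each $D_n$. So a prime $\mfr$ of $S_0$ gives an invariant prime $\mfp_\mfr$ of $R$, the contraction of $\mfr S$. By incomparability this assignment preserves strict inclusions.

\begin{prop}
The space $\Spc(\sfT(A_*)^c)$ has infinite Krull dimension. For $m=3$, the prime thick subcategory $\{X\mid I(X)\nsubseteq\mfp_{(0)}\}$ is not generated by a single object.
\end{prop}
\begin{proof}
The ring $S_0$ has a chain of homogeneous primes of length $m$, and $m$ is arbitrary. This proves the first statement.

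Let $m=3$ and suppose that $X$ is a generator. Choose $y\in I(X)$ outside $\mfp_{(0)}$, so that its image in $S$ is non-zero. Let $\mfr$ be a non-zero prime of $S_0$. By Theorem~A(2) there is a finite $Y$ with $I(Y)\subseteq\mfp_\mfr$ and $I(Y)\nsubseteq\mfp_{(0)}$. Then $Y\in\thick(X)$, so
\[
y\in I(X)\subseteq I(Y)\subseteq\mfp_\mfr.
\]
Thus the image of $y$ in $S$ is divisible by every irreducible homogeneous element of $S_0$. But there are infinitely many of these. Indeed, the monomials $y_{3,1}^{p+1}$ and $y_{3,0}^py_{3,2}$ are coprime and have the same bidegree, and distinct irreducible binary forms in them are coprime. This is a contradiction.
\end{proof}

\end{document}
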